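\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CPM}{{\bf CPM}}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\ev}[1]{\langle#1\rangle}
\newcommand{\qubit}{\mathit{qubit}}
\newcommand{\bit}{\mathit{bit}}
\newcommand{\lol}{\multimap}
\newcommand{\Def}{\mathop{\rm Def}\nolimits}
\newcommand{\Ad}{\mathop{\rm Ad}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\id}{{\rm id}}
\newcommand{\inj}{{\rm in}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}

\begin{document}

\title{Definability in higher-order quantum computation:\\
semidefinite types and an uncomputable Bell scenario}
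\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which higher-order quantum operations can be programmed in the quantum
lambda calculus, at the types whose denotations are finite dimensional. The
answer has two parts. In the first, we describe the closure of the set of
definable elements by a recursion on types. For an explicit class of types,
called tame, this set is given by a semidefinite program.

In the second part, we prove that there is a single Bell scenario, with a fixed
number of questions and two answers, whose set of quantum correlations cannot be
approximated by any algorithm. This sharpens the theorem ${\rm MIP}^*={\rm RE}$,
in which the scenario grows with the input. It follows that every type that is
not tame has an uncomputable set of definable elements, once a fixed number of
bits is added to its inputs and outputs. In particular, no effective family of
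conditions on completely positive maps characterizes the programmable ones,
even at one fixed type and even up to approximation.
\end{abstract}

\section{Introduction}

At first order, we know exactly what a quantum computer can do: up to
approximation, it performs the completely positive, trace non-increasing maps. A
higher-order program also accepts and returns functions, and these functions may
hold parts of an entangled state. One of the original aims of the semantics of
quantum programming was to find an equally good description of what such
programs can do.

Selinger \cite{Sel04} approached this problem with normed cones, and found the
resulting categories unsatisfactory. Selinger and Valiron \cite{SV08} showed that
completely positive maps are fully abstract for a linear calculus. Malherbe
\cite{Mal10} constructed a model of the quantum lambda calculus with duplicable
data, using presheaves and Day's convolution. Pagani, Selinger and Valiron
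\cite{PSV14} gave an adequate model with recursion, and full abstraction was
obtained by Clairambault and de Visme \cite{CdV20} and by Tsukada and Asada
\cite{TA24}. These results tell us when two programs are equal. They leave open
which elements of the model are programs.

The goal of this paper is to answer that question for \emph{finite} types, i.e.,
those built from $1$ and $\qubit$ by $\otimes$, $\oplus$ and $\lol$. The programs
themselves may use duplication, lists and recursion freely. A finite type $A$
denotes a finite dimensional space, and we write $\Def(A)$ for the closure of the
set of denotations of closed terms of type $A$. One might hope to cut out
$\Def(A)$ by norm conditions, by causality conditions as in \cite{KU19}, or at
least by a convergent hierarchy of semidefinite programs. We determine the shapes
of types for which this is possible. Let $A[m]$ be the result of adding $m$ bits
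to the argument and to the result of every function type in $A$. The tame types
are given by a short grammar (Definition~\ref{tame}), and they are closed under
this operation.

\medskip\noindent
{\bf Dichotomy} (Theorem~\ref{dichotomy}). {\em If $A$ is tame, then $\Def(A)$ is
the projection of the feasible set of an explicit semidefinite program. There is
a constant $m_0$ such that, if $A$ is not tame and $m\geq m_0$, then $\Def(A[m])$
is not computable.}
\medskip

The positive half extends the semidefinite description of quantum combs
\cite{GW07,CDP09} and of circuits with classical control of order \cite{WDAB21},
and uses the same purification argument. The negative half can be compared with
Loader's theorem on lambda definability \cite{Loa01}, but it has a different
cause. Two functions that share an entangled state perform a Bell experiment, as
was already observed in \cite{Val08,SV09}. What we need about such experiments is
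the following theorem, which is our main technical result.

\medskip\noindent
{\bf A fixed Bell scenario} (Theorem~\ref{bell}). {\em There is a number $n$, and a
computable map from Turing machines to rational Bell functionals with $n$
questions and two answers per player, such that the quantum value is at least $1$
if the machine halts, and at most $1/2$ otherwise.}
\medskip

There are two closely related results. Ji, Natarajan, Vidick, Wright and Yuen
\cite{JNVWY} proved that quantum values cannot be approximated when the numbers
of questions and answers are unbounded. This is compatible with each individual
correlation set being computable, and so it does not exclude an effective
description of each individual type. Fu, Miller and Slofstra \cite{FMS}, following
\cite{Slo19}, proved that \emph{exact} membership is undecidable in a fixed
scenario. This too is compatible with computability, since a computable compact
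set can have an undecidable membership problem. Theorem~\ref{bell} has both the
fixed scenario and the gap. Its proof uses \cite{JNVWY} as a black box. We store
an arbitrary game in the digits of one rational coefficient, and we give a fixed
system of operator equations that reads the digits and evaluates the game.

\section{Some mathematical background}

In this section we fix notation and state the published results on which we rely.

\subsection{The quantum lambda calculus}

We use the call-by-value calculus of \cite{PSV14}. It is strictly linear, and has
duplicable function types $!(A\lol B)$, lists and recursion. We assume that its
gates include $H$, $T$ and the controlled-not, so that circuits approximate all
unitaries. We put $\bit=1\oplus1$. A finite type without $\lol$ is called
\emph{ground}.

Let $\CPM$ be the category of finite tuples of finite dimensional Hilbert spaces
and completely positive maps. It is compact closed and has biproducts. A
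\emph{register} is a Hilbert space $(\mathbb C^2)^{\otimes k}$, with $k\geq0$,
regarded as an object of $\CPM$. We write $\Ad K$ for the map
$\rho\mapsto K\rho K^\dagger$.

\begin{theorem}[Pagani, Selinger and Valiron \cite{PSV14}]\label{psv}
The calculus has a compositional semantics in which a term $\Gamma\vdash M:A$,
with all types in $\Gamma,A$ finite, denotes a morphism
$\sem M:\sem\Gamma\to\sem A$ of $\CPM$. The linear connectives are interpreted by
the compact closed structure and the biproducts. A closed term of type $1$
denotes its probability of termination.
\end{theorem}

In every typing context there is a divergent term $\Omega$, which denotes $0$. We
use the real and imaginary parts of matrix entries as coordinates.

\begin{definition}
A nonempty compact convex set $K\subseteq\mathbb R^d$ is \emph{computable} if some
algorithm, given a rational linear functional $\ell$ and a rational
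$\varepsilon>0$, computes $\max_K\ell$ to within $\varepsilon$.
\end{definition}

The image of a computable set under a rational linear map is computable. By
Tarski's decision procedure, so is every compact convex set that is semialgebraic
over $\mathbb Q$.

\subsection{Quantum correlations}

A \emph{commuting strategy} with $n$ questions consists of a unit vector $\psi$ in
a Hilbert space and projections $P_1,\ldots,P_n,Q_1,\ldots,Q_n$ with
$P_xQ_y=Q_yP_x$. For a polynomial $f$ in these operators, we put
$\ev f=\langle\psi,f\psi\rangle$. It is a \emph{tensor strategy} if the space is a
tensor product of two finite dimensional spaces, on which the $P_x$ and the $Q_y$
act respectively.

The \emph{correlation} of a strategy is $p(a,b|x,y)=\ev{P_x^aQ_y^b}$, where
$P^1=P$ and $P^0=1-P$. The closure of the set of correlations of tensor
strategies is the compact convex set $C_{qa}(n)$. By Naimark dilation, allowing
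POVMs gives the same set. A \emph{Bell functional} is a rational linear
combination of $1$, $P_x$, $Q_y$ and $P_xQ_y$. It defines a linear functional on
correlations, and its \emph{quantum value} is its maximum on $C_{qa}(n)$. A
\emph{sub-POVM} is a family of positive operators whose sum is at most $1$.

The commuting strategies correspond to the states of the full group
$C^*$-algebra of $\mathbb Z_2^{*n}\times\mathbb Z_2^{*n}$. We need the following
form of the noncommutative Positivstellensatz.

\begin{theorem}[\cite{HM04,NPA08,DLTW08}]\label{npa}
There is a procedure which, given a self-adjoint rational polynomial $f$ in the
$P_x,Q_y$ and a rational $t$, terminates if and only if the maximum of $\ev f$
over all commuting strategies is less than $t$.
\end{theorem}

A \emph{game} consists of a finite set $\cal X$ of questions, a set $\{0,1\}^l$ of
answers, a rational distribution $\nu$ on ${\cal X}^2$, and a predicate
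$V(a,b|x,y)\in\{0,1\}$. Its quantum value is the supremum of the winning
probability over finite dimensional states and local POVMs. We write $\tr_D$ for
the normalized trace on $D\times D$ matrices.

\begin{theorem}[Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY}]\label{mip}
There is a computable map from Turing machines to games with the following
properties. If the machine does not halt, the quantum value is at most $1/2$. If it
halts, there are projective measurements $(\Pi^x_a)_a$ on some $\mathbb C^D$ with
\[
 \sum_{x,y,a,b}\nu(x,y)\,V(a,b|x,y)\,\tr_D(\Pi^x_a\Pi^y_b)\ \geq\ 3/4 .
\]
\end{theorem}

The second assertion says that the winning strategies can be taken to be
synchronous. In fact they reach the value $1$; see \cite{GH24} for this
formulation.

\section{Definable elements at finite types}

In this section we describe $\Def(A)$ by recursion on $A$. The idea is to run a
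program until it first interacts with its environment, and to look at the pieces
into which it has then been divided.

\subsection{Evaluation of open terms}

\begin{lemma}\label{span}
For a finite type $A$, the denotations of closed terms of type $A$ span $\sem A$,
and those of closed terms of type $A\lol1$ span its dual. If $A$ is a function
type, closed values suffice for the first assertion.
\end{lemma}

\begin{proof}
By induction on $A$. For $\qubit$, use the states $|0\rangle$, $|1\rangle$,
$|+\rangle$, $|{+i}\rangle$, and the tests that project onto them and diverge on
failure. For $\otimes$, take products. For $\oplus$, use injections, and case
distinctions with $\Omega$ in one branch. For $B\lol C$, use the values
$\lambda x.(k\,x;\,d)$ and the tests $\lambda f.\,k'(f\,d')$, where $k,k'$ range over
tests for $B,C$ and $d',d$ over closed terms of these types.
\end{proof}

From now on, $\Gamma$ and $\Delta$ are lists of variables of finite function types,
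and $\vec q$ is a list of qubit variables.

\begin{lemma}\label{open}
Let $\vec q,\Gamma\vdash M:A$ with $A$ finite. Then
\[
 \sem M=\sum_j\sem{M_j}\circ(\Ad K_j\otimes\id),\qquad \sum_jK_j^\dagger K_j\leq1,
\]
where the sum is countable, and each $\vec q_j,\Gamma\vdash M_j:A$ is either a value
or of the form $E[f\,W]$, with $E$ an evaluation context, $f\in\Gamma$ and $W$ a
value.
\end{lemma}

\begin{proof}
Reduce $M$, treating the variables of $\Gamma$ as inert values and following both
outcomes of each measurement. The resulting tree of terms does not depend on the
quantum state. Its leaves $M_j$ have the stated form. Along the branch leading to
$M_j$, the unnormalized state is multiplied by a product $K_j$ of initializations,
gates and measurement operators, and $\sum_jK_j^\dagger K_j\leq1$.

Substitute closed values for $\Gamma$, and pass the result to a closed test of type
$A\lol1$. Substitution of values commutes with reduction. So the termination
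probability of $M$ on a state $\rho$ is the sum of those of the $M_j$ on
$K_j\rho K_j^\dagger$. Each of these probabilities is linear in the state. It
agrees with the denotation on the product states used in Lemma~\ref{span}, by
Theorem~\ref{psv}, and hence on all states. The equation now follows from
Lemma~\ref{span}.
\end{proof}

\subsection{Positions and moves}

By distributing $\otimes$ over $\oplus$, we write a finite type as a sum of
\emph{cases}. A case $c$ consists of a register $H_c$ and a list $\Gamma_c$ of
function types. A value in the context $\vec q,\Gamma$ has the form
$\inj_c(\vec r,W_1,\ldots,W_s)$, where $\vec r$ are qubit variables and the $W_i$ are
values of function type. By linearity, each free variable belongs to exactly one
of these components.

\begin{definition}
A \emph{position} is a pair $\pi=(\Gamma\vdash A)$ with $A$ finite. We put
$X_\pi=\sem\Gamma\lol\sem A$. For the register $H$ of $\vec q$, we let
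$D_\pi(H)\subseteq\CPM(H,X_\pi)$ be the closure of the set of curried denotations
of terms $\vec q,\Gamma\vdash M:A$. Thus $\Def(A)=D_{\vdash A}(\mathbb C)$.

A \emph{thread} is a position of the form $\theta=(\Delta\vdash B\lol C)$. For a
case $c$ of $B$, we put $\theta c=(\Delta,\Gamma_c\vdash C)$.
\end{definition}

A morphism $t:H\to X_\theta$ is the same as a family of morphisms
$t_c:H\otimes H_c\to X_{\theta c}$. Applying a term to each case, and conversely
abstracting over a case distinction, we get
\begin{equation}\label{curry}
 t\in D_\theta(H)\iff t_c\in D_{\theta c}(H\otimes H_c)\text{ for all }c.
\end{equation}

\begin{definition}
A \emph{move} $\mu$ in the position $\pi=(\Gamma\vdash A)$ is one of the following.
\begin{itemize}
\item[-] A \emph{return}: a case $c$ of $A$, with $\Gamma_c=F_1,\ldots,F_s$, and a
partition of $\Gamma$ into possibly empty lists $\Delta_1,\ldots,\Delta_s$. Its
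threads are the $(\Delta_i\vdash F_i)$. If $s=0$, then $\Gamma$ must be empty.
\item[-] A \emph{call}: a variable $f:B\lol C$ of $\Gamma$, a case $c$ of $B$, with
$\Gamma_c=F_1,\ldots,F_s$, and a partition of the rest of $\Gamma$ into
$\Delta_0,\ldots,\Delta_s$. Its threads are the $(\Delta_i\vdash F_i)$ and the
continuation $(\Delta_0\vdash C\lol A)$.
\end{itemize}
In both cases we put $H_\mu=H_c$.
\end{definition}

Given terms $M_i$ for the threads, we can form $\inj_c(\vec r,M_1,\ldots,M_s)$ for a
return, or $M_0(f\,\inj_c(\vec r,M_1,\ldots,M_s))$ for a call. The denotation of
this term is $\alpha_\mu\circ(\id\otimes\bigotimes_i\sem{M_i})$, for a fixed
structural morphism
\[
 \alpha_\mu:H_\mu\otimes\bigotimes_{\theta\text{ thread of }\mu}X_\theta\longrightarrow X_\pi
\]
with rational coordinates. A position has finitely many moves. If $\theta$ is a
thread of one of them, then each $\theta c$ contains fewer symbols $\lol$ than
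$\pi$. Therefore (\ref{curry}) and the next theorem determine every $D_\pi(H)$ by
recursion, without reference to terms.

\begin{theorem}\label{recursion}
$D_\pi(H)$ is the closure of the set of finite sums
\begin{equation}\label{sum}
 \sum_j\alpha_{\mu_j}\circ\Big(\id\otimes\bigotimes_\theta t_{j,\theta}\Big)\circ\Ad K_j ,
\end{equation}
where $\mu_j$ is a move, $\theta$ ranges over its threads,
$t_{j,\theta}\in D_\theta(H_{j,\theta})$ for some register $H_{j,\theta}$, and the
operators $K_j:H\to H_{\mu_j}\otimes\bigotimes_\theta H_{j,\theta}$ satisfy
$\sum_jK_j^\dagger K_j\leq1$. This set is compact and convex.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{open} to a term. A value $M_j$ determines a return, whose threads
are implemented by its components. A term $E[f\,W]$ has the same denotation as
$(\lambda z.E[z])(f\,W)$, and determines a call. In both cases, the qubits are
divided among the message and the threads. So the denotation is a limit of sums
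(\ref{sum}).

Conversely, the instrument $(K_j)_j$, completed by a failure outcome, can be
approximated by a circuit followed by measurements. On failure we run $\Omega$. On
outcome $j$ we make the move $\mu_j$, using terms that approximate the
$t_{j,\theta}$. Convexity is clear from (\ref{sum}), and boundedness follows by
induction on the number of symbols $\lol$.
\end{proof}

\begin{remark}
Each $D_\pi$ is a presheaf on the category of registers and superoperators. The
way in which (\ref{sum}) combines several threads is the image in $\CPM$ of the
Day convolution of their presheaves, which is the tensor product used in
\cite{Mal10}.
\end{remark}

\subsection{Tame types}

\begin{definition}\label{tame}
Let $G$ range over ground types. The \emph{input types} $N$ and the \emph{tame
types} $P$ are given by
\begin{align*}
 N&::=G\mid N\otimes N\mid N\oplus N\mid G\lol N,\\
 P&::=G\mid G\otimes P\mid P\otimes G\mid P\oplus P\mid N\lol P .
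\end{align*}
A position $(\Gamma\vdash A)$ is \emph{tame} if $A$ is tame and $\Gamma$ consists of
input types.
\end{definition}

In a tame position, every move has at most one thread $\theta$, and the positions
$\theta c$ are again tame.

For a move $\mu$, define $\eta_\mu:H\to H_\mu\otimes(H\otimes H_\mu)$ by
$v\mapsto\sum_i|i\rangle\otimes v\otimes|i\rangle$. Every operator
$K:H\to H_\mu\otimes H'$ factors uniquely as $K=(1\otimes\hat K)\eta_\mu$, with
$\hat K:H\otimes H_\mu\to H'$, and then
$K^\dagger K=\tr_{H_\mu}(\hat K^\dagger\hat K)$.

\begin{definition}\label{sdp}
For a tame position $\pi$, we define $\cC_\pi(H)$ by recursion. It is the set of
pairs $(w,T)$, with $T\geq0$ an operator on $H$, for which there are operators
$S_\mu\geq0$ on $H\otimes H_\mu$ and maps $t_\mu$, one for each move, such that:
\begin{itemize}
\item[(a)] $\sum_\mu\tr_{H_\mu}S_\mu\leq T$ and
$w=\sum_\mu\alpha_\mu\circ(\id\otimes t_\mu)\circ\Ad\eta_\mu$;
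\item[(b)] if $\mu$ has no thread, then $t_\mu(\rho)=\tr(S_\mu\rho)$;
\item[(c)] if $\mu$ has the thread $\theta$, then
$(t_{\mu,c},\,S_\mu\otimes1)\in\cC_{\theta c}(H\otimes H_\mu\otimes H_c)$ for all $c$.
\end{itemize}
\end{definition}

Unfolding this definition gives a finite system of rational linear equations and
linear matrix inequalities. For fixed $T$ all its variables are bounded, so the set
of possible $w$ is compact.

\begin{proposition}\label{tameprop}
For tame $\pi$, we have $(w,T)\in\cC_\pi(H)$ if and only if
$w=w'\circ\Ad T^{1/2}$ for some $w'\in D_\pi(H)$.
\end{proposition}

\begin{proof}
If $\sum_jK_j^\dagger K_j\leq T$, then $K_j=L_jT^{1/2}$ with
$\sum_jL_j^\dagger L_j\leq1$. Since instruments can be approximated by terms, this
shows, for any position:
\begin{itemize}
\item[($*$)] if $w_j\in D_\pi(H_j)$ and $\sum_jK_j^\dagger K_j\leq T$, then
$\sum_jw_j\circ\Ad K_j=w'\circ\Ad T^{1/2}$ for some $w'\in D_\pi(H)$.
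\end{itemize}
We now use induction on the number of symbols $\lol$.

$(\Leftarrow)$ By compactness, we may assume that $w'$ is a sum (\ref{sum}). Then $w$
is a sum of the same form with $\sum_jK_j^\dagger K_j\leq T$. Put
\[
 S_\mu=\sum_{j:\,\mu_j=\mu}\hat K_j^\dagger\hat K_j,\qquad
 t_\mu=\sum_{j:\,\mu_j=\mu}t_{j,\theta}\circ\Ad\hat K_j ,
\]
omitting $t_{j,\theta}$ if $\mu$ has no thread. Conditions (a) and (b) are
immediate. Condition (c) follows from (\ref{curry}), from ($*$) applied to the
operators $\hat K_j\otimes1$, and from the induction hypothesis.

$(\Rightarrow)$ If $\mu$ has the thread $\theta$, the induction hypothesis and
(\ref{curry}) give $t_\mu=t'_\mu\circ\Ad S_\mu^{1/2}$ with
$t'_\mu\in D_\theta(H\otimes H_\mu)$. We take the single operator
$\hat K=S_\mu^{1/2}$. If $\mu$ has no thread, we write
$S_\mu=\sum_j\hat K_j^\dagger\hat K_j$ with linear forms $\hat K_j$. This expresses
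$w$ as a sum (\ref{sum}) with $\sum_jK_j^\dagger K_j\leq T$. Writing
$K_j=L_jT^{1/2}$ and applying Theorem~\ref{recursion} completes the proof.
\end{proof}

\section{A Bell scenario with uncomputable correlations}

The goal of this section is to prove Theorem~\ref{bell}. It does not depend on the
lambda calculus.

\subsection{Outline of the procedure}

The construction has four steps.
\begin{itemize}
\item Traces of polynomials of bounded degree, in a bounded number of
contractions, can be read off from a correlation of bounded size that satisfies
certain linear constraints.
\item A game of any size can be written as a polynomial $F$ in three unitaries. The
degree of $F$ is unbounded.
\item A fixed system of equations of bounded degree evaluates $F$. The polynomial
enters only through two rational coefficients of the system.
\item The constraints can be absorbed into the Bell functional, with computable
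Lagrange multipliers.
\end{itemize}
The first step is a von Staudt construction, as used in matroid theory
\cite{KPY23}, combined with the description of synchronous correlations by traces
\cite{PSSTW16}. The third uses a clock in the manner of Feynman and Kitaev.
Storing an input in the digits of a parameter is familiar from \cite{CPW15}, and
\cite{FMS} also passes an input to a fixed scenario through a parameter.

All polynomials in this section have rational coefficients. For a polynomial $f$
in the $P_x$, let $\tilde f$ be obtained by reversing each monomial and replacing
each $P_x$ by $Q_x$. Suppose that a strategy satisfies $\ev{(P_x-Q_x)^2}=0$ for all
$x$. Then $P_x\psi=Q_x\psi$, and hence $f\psi=\tilde f\psi$ for all $f$. It follows
that $\tau(f)=\ev f$ is a trace on the $C^*$-algebra generated by the $P_x$. We call
such a strategy \emph{synchronous}, and we write $\cA$ for the quotient of this
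algebra on which $\tau$ is faithful.

\subsection{Moments as correlations}

\begin{lemma}\label{moments}
Given $r$ and $d$, there are a number $n$, a finite set $\Lambda$ of Bell
functionals with $n$ questions, and polynomials $e,\xi_1,\ldots,\xi_r$ in the $P_x$,
with the following properties.
\begin{itemize}
\item[(a)] In every strategy, each $\xi_i$ is a contraction.
\item[(b)] A commuting strategy on which $\Lambda$ vanishes is synchronous. In its
algebra $\cA$, the element $e$ is a projection and the $\xi_i$ lie in $e\cA e$.
\item[(c)] From a $*$-polynomial $f$ of degree at most $d$ in $r$ variables, one can
compute a Bell functional $[f]$ such that $\ev{[f]}=\re\tau(f(\xi))$ whenever
$\Lambda$ vanishes. Here $f(\xi)$ is evaluated in $e\cA e$, with unit $e$.
\item[(d)] For any contractions $Z_1,\ldots,Z_r$ on $\mathbb C^D$, there is a tensor
strategy on which $\Lambda$ vanishes and $\ev{[f]}=\frac13\re\tr_Df(Z)$ for all such $f$.
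\end{itemize}
\end{lemma}

\begin{proof}
Let $W$ be the ball of radius $d$ in the free group on generators
$s_1,s_1',\ldots,s_r,s_r'$. We take the following projections as the $P_x$:
\begin{itemize}
\item[-] $E_1,E_2,E_3$;
\item[-] $A^\pm,B^\pm$, for each $w\in W$ and each pair $ij\in\{12,23,13\}$;
\item[-] $C_{v,w}$, for all $v,w\in W$ with $vw\in W$.
\end{itemize}
Write $S^{ij}_w=A^+-A^-$ for the projections indexed by $w$ and $ij$. Consider the
linear relations
\begin{gather*}
 E_1+E_2+E_3=1,\qquad A^++A^-=B^++B^-=E_i+E_j,\\
 5(B^+-B^-)=3S^{ij}_w+4(E_i-E_j),\qquad
 3C_{v,w}=1+S^{12}_v+S^{23}_w+S^{13}_{vw}.
\end{gather*}
Let $\Lambda$ consist of the Bell functionals $(P_x-Q_x)^2$, and $L\tilde L$ for each
of these relations $L=0$. If $\Lambda$ vanishes, then the strategy is synchronous
and $\tau(L^2)=0$, so the relations hold in $\cA$.

In that case, the $E_i$ are orthogonal, and $S=S^{ij}_w$ and $B^+-B^-$ both have
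square $E_i+E_j$. Squaring the third relation shows that $S$ anticommutes with
$E_i-E_j$. Therefore $S=a+a^\dagger$, where $a=E_iSE_j$ satisfies $aa^\dagger=E_i$ and
$a^\dagger a=E_j$. Call this element $a_w$, $b_w$ or $c_w$ according as $ij$ is $12$,
$23$ or $13$. The $(1,3)$ block of the equation $C_{v,w}^2=C_{v,w}$ says that
\[
 a_vb_w=c_{vw}.
\]
In particular, $a_1b_w=c_w=a_wb_1$. Hence $a_va_1^\dagger a_wb_1=a_{vw}b_1$, and the
unitaries $U_w=a_wa_1^\dagger$ of $E_1\cA E_1$ satisfy $U_vU_w=U_{vw}$ whenever
$v,w,vw\in W$. Moreover,
\[
 \ev{S^{12}_w\tilde S^{12}_1}=\tau(S^{12}_wS^{12}_1)=2\re\tau(U_w),
\]
and $S^{12}_w\tilde S^{12}_1$ is a Bell functional.

The element $U_w$ is given by the polynomial $E_1S^{12}_wS^{12}_1E_1$, which is a
contraction in every strategy. Put $e=E_1$ and $\xi_i=(U_{s_i}+U_{s_i'})/2$. A
$*$-polynomial of degree at most $d$ in the $\xi_i$ expands as a rational combination
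of the $U_w$. This proves (a), (b) and (c).

For (d), use the polar decomposition to write each $Z_i$ as the average of two
unitaries. They define a representation $w\mapsto V_w$ of the free group. On
$\mathbb C^3\otimes\mathbb C^D$, put $E_i=|i\rangle\langle i|\otimes1$ and
$S^{ij}_w=|i\rangle\langle j|\otimes V_w+|j\rangle\langle i|\otimes V_w^\dagger$.
Solving the linear relations for $A^\pm$, $B^\pm$ and $C_{v,w}$ gives projections.
Finally, let $Q_x$ be the transpose of $P_x$ on a second copy of the space, and let
$\psi$ be maximally entangled.
\end{proof}

\subsection{Games as polynomials in three variables}\label{gamepoly}

Fix a game from Theorem~\ref{mip}. Number the pairs $(x,i)$, with $x\in\cal X$ and
$1\leq i\leq l$, from $0$ to $J-1$, and let $j(x,i)$ be the number of $(x,i)$. We
define $*$-polynomials in variables $g_1,g_2,g_3$ by
\begin{gather*}
 X_j=(g_1^\dagger)^jg_2\,g_1^j,\qquad R=\tfrac12(1+g_3),\\
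 K^x_a=\prod_{i=1}^l\tfrac12\big(1+(-1)^{a_i}X_{j(x,i)}\big),\qquad
 M^x_a=(K^x_a)^\dagger K^x_a,\\
 F=\sum_{x,y,a,b}\nu(x,y)\,V(a,b|x,y)\,R^\dagger M^x_aR\,M^y_b\ -\ \tfrac12R^\dagger R .
\end{gather*}

\begin{lemma}\label{game}
If $g_1,g_2$ are contractions, then $(M^x_a)_a$ is a sub-POVM for each $x$. If the
machine halts, there are finite dimensional unitaries $g_1,g_2,g_3$ for which the
normalized trace of $F$ is at least $1/(4J)$.
\end{lemma}

\begin{proof}
For a contraction $X$, we have
$\sum_\pm\frac14(1\pm X)^\dagger(1\pm X)=\frac12(1+X^\dagger X)\leq1$. The first
assertion follows by summing over $a_1,\ldots,a_l$ in turn.

For the second, take the measurements $\Pi^x_a$ of Theorem~\ref{mip}, and put
$Y_{j(x,i)}=\sum_a(-1)^{a_i}\Pi^x_a$. On $\mathbb C^J\otimes\mathbb C^D$, let $g_1$ be
the cyclic shift $|j\rangle\mapsto|j+1\rangle$, let
$g_2=\sum_j|j\rangle\langle j|\otimes Y_j$, and let $g_3=2|0\rangle\langle0|-1$. Then
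$R$ is the projection onto block $0$. The $X_j$ are block diagonal, and on block $0$
we have $X_j=Y_j$ and $M^x_a=\Pi^x_a$. So the normalized trace of $F$ is at least
$(3/4-1/2)/J$.
\end{proof}

When the $g_i$ are unitary, we can clear denominators and write
\begin{equation}\label{words}
 \kappa F=v_1+\cdots+v_T,
\end{equation}
where $\kappa$ and $T$ are positive integers, and each $v_t$ is plus or minus a word
in the $g_i^{\pm1}$. Put $\delta=1/T$.

\subsection{A universal system of equations}

We use nine \emph{instructions} $\sigma=0,\ldots,8$. Instruction $\sigma$ stands for
an affine map $z\mapsto\gamma_\sigma z+c_\sigma$, and the pairs
$(\gamma_\sigma,c_\sigma)$ are
\[
 (g_i,0)\text{ and }(g_i^\dagger,0)\text{ for }i=1,2,3,\qquad(-1,0),\qquad(1,\delta),\qquad(0,0).
\]
We call the last two \emph{add} and \emph{stop}. By (\ref{words}),
\[
 \delta\kappa F=v_1\Big(\delta+v_1^{-1}v_2\big(\delta+\cdots+v_{T-1}^{-1}v_T(\delta+0)\cdots\big)\Big).
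\]
Let $\sigma_0,\ldots,\sigma_{L-1}$ be the following program: spell $v_1$, add, spell
$v_1^{-1}v_2$, add, and so on, with a final stop. Put $z_{L-1}=0$ and
\begin{equation}\label{horner}
 z_j=\gamma_{\sigma_j}z_{j+1}+c_{\sigma_j}\qquad(0\leq j<L-1).
\end{equation}
Then $z_0=\delta\kappa F$. Each $z_j$ is $\delta$ times a sum of at most $T$ signed
words, and so it is a contraction when the $g_i$ are unitary.

We encode the program by the unique solution of
\[
 27\,\vartheta_j=3\sigma_j+\vartheta_{j+1}\qquad(j\in\mathbb Z/L).
\]
The $\vartheta_j$ are rational and lie in $[0,1]$.

\begin{definition}\label{system}
The \emph{system} $\Sigma$ has the sixteen variables
$g_1,g_2,g_3,u,h,k,z,p_0,\ldots,p_8$ and the following equations.
\begin{itemize}
\item[(1)] $g_1,g_2,g_3,u$ are unitary, $h$ is self-adjoint, $k$ and the $p_\sigma$ are
projections, and $\sum_\sigma p_\sigma=1$.
\item[(2)] $u$ and $k$ commute with the $g_i$, and $h$ commutes with the $p_\sigma$.
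\item[(3)] $27h=\sum_\sigma3\sigma\,p_\sigma+u^\dagger hu$.
\item[(4)] $hk=\vartheta_0k$.
\item[(5)] $z=\sum_\sigma(\gamma_\sigma u^\dagger zu+c_\sigma)\,p_\sigma$.
\end{itemize}
\end{definition}

These equations have degree at most $5$. They depend on the game only through the
two numbers $\vartheta_0$ and $\delta$.

\begin{lemma}\label{sound}
Every solution of $\Sigma$ by contractions in a unital $C^*$-algebra satisfies
$zk=\delta\kappa Fk$.
\end{lemma}

\begin{proof}
Put $k_j=u^jk$. We claim that $hk_j=\vartheta_jk_j$ and $p_{\sigma_j}k_j=k_j$ for
all $j$. For $j=0$, the first equation is (4). Suppose that it holds for $j$. Since
$p_\sigma$ commutes with $h$, equation (3) gives
\[
 u^\dagger hu\cdot p_\sigma k_j=(27\vartheta_j-3\sigma)\,p_\sigma k_j
 =\big(3(\sigma_j-\sigma)+\vartheta_{j+1}\big)\,p_\sigma k_j .
\]
For $\sigma\neq\sigma_j$, the scalar has absolute value at least $2$, while
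$u^\dagger hu$ is a contraction. Hence $p_\sigma k_j=0$, and so
$p_{\sigma_j}k_j=k_j$. For $\sigma=\sigma_j$, the displayed equation now gives
$hk_{j+1}=\vartheta_{j+1}k_{j+1}$. This proves the claim.

Put $y_j=u^{-j}zk_j$. Multiply (5) by $k_j$ on the right and by $u^{-j}$ on the left.
Since $u$ commutes with each $\gamma_\sigma$, we obtain
\[
 y_j=\gamma_{\sigma_j}y_{j+1}+c_{\sigma_j}k .
\]
The last instruction is stop, so $y_{L-1}=0$. Comparing with (\ref{horner}), we get
$y_j=z_jk$ for all $j<L$. The case $j=0$ is the assertion.
\end{proof}

\begin{lemma}\label{complete}
Any unitaries $g_1,g_2,g_3$ on $\mathbb C^{D'}$ extend to a solution of $\Sigma$ by
contractions on $\mathbb C^L\otimes\mathbb C^{D'}$, in which the normalized trace of
$zk$ is $\delta\kappa\tr_{D'}(F)/L$.
\end{lemma}

\begin{proof}
Let the $g_i$ act on the second factor, let $u$ be the cyclic shift
$|j\rangle\mapsto|j+1\rangle$ on the first, and put
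\[
 k=|0\rangle\langle0|,\qquad
 h=\sum_j\vartheta_j|j\rangle\langle j|,\qquad
 p_\sigma=\sum_{j:\,\sigma_j=\sigma}|j\rangle\langle j|,\qquad
 z=\sum_j|j\rangle\langle j|\otimes z_j .
\]
Equations (1), (2) and (4) are clear. Equations (3) and (5) are the recursions for
$\vartheta_j$ and $z_j$. Finally, $zk=|0\rangle\langle0|\otimes\delta\kappa F$.
\end{proof}

\subsection{Removing the constraints}

\begin{lemma}\label{lagrange}
Let $f$ be a self-adjoint polynomial in the $P_x,Q_y$, and let $\ell_1,\ldots,\ell_s$
be Bell functionals. Suppose that $\ev f\leq0$ in every commuting strategy on which
all the $\ell_i$ vanish. From these data and a rational $\varepsilon>0$, one can
compute rationals $\lambda_i$ such that
$\ev{f+\sum_i\lambda_i\ell_i}<\varepsilon$ in every commuting strategy.
\end{lemma}

\begin{proof}
The expression $\ev{f+\sum_i\lambda_i\ell_i}$ is affine in $\lambda\in\mathbb R^s$.
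It is affine and continuous in the state, which ranges over a compact convex set.
By the minimax theorem \cite{Sion58},
\[
 \inf_\lambda\ \max_{\rm states}\ \Big\langle f+\sum_i\lambda_i\ell_i\Big\rangle
 =\sup_{\rm states}\ \inf_\lambda\ \Big\langle f+\sum_i\lambda_i\ell_i\Big\rangle\leq0,
\]
because the inner infimum on the right is $-\infty$ unless all the $\ell_i$ vanish.
So a suitable $\lambda$ exists, and by continuity it can be taken rational. We find
one by running the procedure of Theorem~\ref{npa} on all rational $\lambda$ in
parallel.
\end{proof}

\subsection{Uncomputability in a fixed scenario}

\begin{theorem}\label{bell}
There is a number $n$, and a computable map from Turing machines to Bell
functionals $\ell$ with $n$ questions and two answers, such that the quantum value
of $\ell$ is at least $1$ if the machine halts, and at most $1/2$ otherwise. In
particular, $C_{qa}(n)$ is not computable.
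\end{theorem}

\begin{proof}
Apply Lemma~\ref{moments} with $r=16$ and $d=10$. This fixes $n$, independently of
the machine. We identify the sixteen variables of $\Sigma$ with the polynomials
$\xi_1,\ldots,\xi_{16}$.

Given a machine, compute its game and its system $\Sigma$. Let
$\ell_1,\ldots,\ell_s$ consist of $\Lambda$, together with $[\rho^\dagger\rho]$ for
each equation $\rho=0$ of $\Sigma$. Put $o=[zk]$ and $Z=Rk$, and define the
self-adjoint polynomial
\[
 \beta=\sum_{x,y,a,b}\nu(x,y)\,V(a,b|x,y)\,Z^\dagger M^x_aZ\,\tilde M^y_b\ -\ \tfrac12Z^\dagger Z .
\]
We establish three facts.

\medskip\noindent
{\bf (i)} \emph{In every commuting strategy on which the $\ell_i$ vanish,
$\ev o=\delta\kappa\ev\beta$.}

The strategy is synchronous. Since $\tau$ is faithful on $\cA$, the variables solve
$\Sigma$ in $e\cA e$. By Lemma~\ref{sound}, $\ev o=\delta\kappa\re\tau(Fk)$. The
projection $k$ commutes with the $g_i$, and so
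\[
 \tau(R^\dagger M^x_aRM^y_bk)=\tau(Z^\dagger M^x_aZM^y_b)=\ev{Z^\dagger M^x_aZ\tilde M^y_b},
 \qquad \tau(R^\dagger Rk)=\ev{Z^\dagger Z}.
\]
As $Z\in e\cA e$, it makes no difference here whether constants are read as
multiples of $e$ or of $1$. This proves (i).

\medskip\noindent
{\bf (ii)} \emph{If the machine does not halt, then $\ev\beta\leq0$ in every tensor
strategy, whether or not the $\ell_i$ vanish.}

By Lemmas~\ref{moments}(a) and \ref{game}, the families $(M^x_a)_a$ are sub-POVMs on
the first tensor factor. The operator $\tilde M^y_b$ is obtained by evaluating $M^y_b$
at the transposes of the $Q_x$, and transposing the result. So the families
$(\tilde M^y_b)_b$ are sub-POVMs on the second factor. Put $\phi=Z\psi$. Then
\[
 \ev\beta=\sum_{x,y,a,b}\nu(x,y)\,V(a,b|x,y)\,\langle\phi,M^x_a\tilde M^y_b\phi\rangle-\tfrac12\|\phi\|^2 .
\]
Completing the sub-POVMs to POVMs can only increase the sum. It is therefore at
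most $\|\phi\|^2$ times the quantum value of the game, which is at most $1/2$.

\medskip\noindent
{\bf (iii)} \emph{If the machine halts, there is a tensor strategy on which the
$\ell_i$ vanish and $\ev o\geq\varepsilon$, where $\varepsilon=\delta\kappa/(12JL)$.}

This follows from Lemmas~\ref{game}, \ref{complete} and \ref{moments}(d), in that
order. Note that $\varepsilon$ is computed from the game alone.

\medskip
By (i), Lemma~\ref{lagrange} applies to $f=o-\delta\kappa\beta$, whether or not the
machine halts. So we can compute rationals $\lambda_i$ such that
\[
 \Big\langle o+\sum_i\lambda_i\ell_i\Big\rangle<\delta\kappa\ev\beta+\varepsilon/2
\]
in every commuting strategy. Put $\ell=(o+\sum_i\lambda_i\ell_i)/\varepsilon$. This is
a Bell functional with $n$ questions. By (iii), its quantum value is at least $1$ if
the machine halts. By (ii), it is at most $1/2$ otherwise.
\end{proof}

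\section{A dichotomy theorem for finite types}

We now return to the lambda calculus. We first treat two particular types, and then
show that one of them occurs in every type that is not tame.

\subsection{Two basic types}

Let $X=\bit^{\otimes m}$, with $m\geq1$, and put
\[
 B_1=(X\lol\bit)\otimes(X\lol\bit),\qquad B_2=((X\lol\bit)\lol X)\lol\bit .
\]
Both types denote the space of real arrays $p(a,b|x,y)$, with $a,b\in\{0,1\}$ and
$x,y\in\{0,1\}^m$. Fix $m_0\geq1$ such that $2^{m_0}$ is at least the number $n$ of
Theorem~\ref{bell}.

\begin{proposition}\label{basic}
For $m\geq m_0$, the sets $\Def(B_1)$ and $\Def(B_2)$ are not computable.
\end{proposition}

\begin{proof}
Let $\theta$ be the thread $(\vdash X\lol\bit)$. By (\ref{curry}) and
Theorem~\ref{recursion}, $D_\theta(H)$ consists of the families, indexed by
$x\in\{0,1\}^m$, of two-outcome sub-POVMs on $H$.

The only move in $(\vdash B_1)$ is a return with two threads $\theta$. By
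(\ref{curry}), $\Def(B_2)$ is $D_\pi(\mathbb C)$ for
$\pi=(f:(X\lol\bit)\lol X\vdash\bit)$. The only move in $\pi$ is a call of $f$. It
also has two threads $\theta$, namely the argument and the continuation. So, by
Theorem~\ref{recursion}, both sets are the closure of the set of arrays
\[
 p(a,b|x,y)=\sum_j\langle\psi_j,(M^{j,x}_a\otimes N^{j,y}_b)\psi_j\rangle,
 \qquad\sum_j\|\psi_j\|^2\leq1,
\]
where the $M^{j,x}$ and $N^{j,y}$ are sub-POVMs on registers.

This set contains $C_{qa}(2^m)$, and each of its points is bounded coordinatewise by
a point of $C_{qa}(2^m)$. So a functional with nonnegative coefficients has the same
maximum on both sets. Regard the functional $\ell$ of Theorem~\ref{bell} as a
functional on $C_{qa}(2^m)$ that ignores the extra questions. Adding a large integer
$t$ to all its coefficients makes them nonnegative, and increases its quantum value
by $4^mt$. Hence an algorithm for either set would decide the halting problem.
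\end{proof}

\subsection{Definable retracts}

For finite types, we write $A\lhd B$ if there are closed terms $s:A\lol B$ and
$r:B\lol A$ whose denotations are rational linear maps with
$\sem r\circ\sem s=\id$. In that case, $\Def(A)=\sem r(\Def(B))$. So if $\Def(A)$ is not
computable, then neither is $\Def(B)$.

\begin{lemma}\label{retract}
The relation $\lhd$ is a preorder, and $\otimes$, $\oplus$, $\lol$ are monotone for it
in both arguments. For all finite $A$ and $B$, we have $1\lhd A$, and $A$ is a retract
of each of $A\otimes B$, $B\otimes A$, $A\oplus B$, $B\oplus A$ and $B\lol A$.
\end{lemma}

\begin{proof}
The first assertion follows from functoriality. For $A\lhd A\oplus B$ and
$A\lhd B\oplus A$, use an injection, and a case distinction with $\Omega$ in the other
branch. We have $1\lhd\qubit$, by preparing a qubit and then measuring it. Since
$1\otimes1$ and $1\lol1$ are definably isomorphic to $1$, we get $1\lhd A$ by
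induction. The remaining claims follow from monotonicity and the definable
isomorphisms $A\cong A\otimes1\cong1\otimes A\cong1\lol A$.
\end{proof}

\begin{definition}
The type $A[m]$ is defined by recursion on the finite type $A$. The operation fixes
$1$ and $\qubit$, commutes with $\otimes$ and $\oplus$, and satisfies
\[
 (B\lol C)[m]=(B[m]\otimes X)\lol(C[m]\otimes X).
\]
\end{definition}

\begin{lemma}\label{wild}
Let $A$ be a finite type.
\begin{itemize}
\item[(a)] If $A$ is not ground, then $(X\lol\bit)\lhd A[m]$.
\item[(b)] If $A$ is not an input type, then $((X\lol\bit)\lol X)\lhd A[m]$.
\item[(c)] If $A$ is not tame, then $B_1\lhd A[m]$ or $B_2\lhd A[m]$.
\end{itemize}
\end{lemma}

\begin{proof}
Each part is by induction on $A$, using Lemma~\ref{retract} and $\bit\lhd X$.

(a) The claim is immediate for a function type. A tensor or sum that is not ground
has a component that is not ground.

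(b) A tensor or sum that is not an input type has a component that is not an input
type. Let $A=B\lol C$. If $C$ is not an input type, use $C[m]\lhd A[m]$. Otherwise $B$
is not ground, so $(X\lol\bit)\lhd B[m]\otimes X$ by (a). Also $X\lhd C[m]\otimes X$,
and the claim follows by monotonicity.

(c) A sum that is not tame has a component that is not tame. Let $A=B\otimes C$. If
neither factor is ground, then $B_1\lhd A[m]$ by (a). Otherwise, one factor is ground
and the other is not tame. Finally, let $A=B\lol C$. If $C$ is not tame, use
$C[m]\lhd A[m]$. Otherwise $B$ is not an input type, and (b) gives $B_2\lhd A[m]$.
\end{proof}

\subsection{The dichotomy}

\begin{theorem}\label{dichotomy}
Let $A$ be a finite type.
\begin{itemize}
\item[(a)] If $A$ is tame, then so is every $A[m]$, and
$\Def(A)=\{w\mid(w,1)\in\cC_{\vdash A}(\mathbb C)\}$. This is the projection of the
feasible set of a rational semidefinite program, which can be computed from $A$. In
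particular, $\Def(A)$ is computable.
\item[(b)] If $A$ is not tame, then $\Def(A[m])$ is not computable for any $m\geq m_0$.
\end{itemize}
\end{theorem}

\begin{proof}
Ground types, input types and tame types are each closed under tensoring with $X$, so
$A[m]$ is tame whenever $A$ is. The rest of (a) is Proposition~\ref{tameprop}. Part
(b) follows from Lemma~\ref{wild}(c) and Proposition~\ref{basic}.
\end{proof}

\begin{corollary}\label{nomodel}
For $m=m_0$ and $i=1,2$, the rational linear inequalities that hold for all programs
of type $B_i$ do not form a recursively enumerable set. Moreover, $\Def(B_i)$ is not
the intersection of any computable sequence of compact semialgebraic sets defined
over $\mathbb Q$.
\end{corollary}

\begin{proof}
The proof of Proposition~\ref{basic} computes, from a machine, a functional $\ell'$ and
an integer $t'$ with the following property. The maximum of $\ell'$ on $\Def(B_i)$ is
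at least $t'+1$ if the machine halts, and at most $t'+1/2$ otherwise. This gives the
first assertion.

Suppose that a sequence as in the second assertion exists. By compactness, the machine
fails to halt if and only if $\ell'<t'+1$ on the intersection of some finite initial
part of the sequence. For each initial part, this condition is decidable. So the
non-halting machines could be enumerated, a contradiction.
\end{proof}

\begin{remark}
The result at the type $B_1$ does not depend on the choice of model, or on recursion.
The number $p(a,b|x,y)$ is an observable probability, namely that the two functions
answer $a$ and $b$ when they are applied to $x$ and $y$. The result also holds for the
affine calculus without recursion that is modelled in \cite{Mal10}. There, a closed term
of type $B_1$ always evaluates to a pair of values with disjoint sets of qubits.
Applying either value to a question performs a POVM on its own qubits. Conversely, every
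tensor strategy can be approximated in this way. So the closure of the set of observable
behaviours is exactly $C_{qa}(2^m)$, and Theorem~\ref{bell} applies.
\end{remark}

\section{Conclusions and future work}

We have described the definable elements of the quantum lambda calculus at all finite
types, up to approximation. The description is a semidefinite program when each move
leaves at most one thread. As soon as a move can leave two threads, and the ground types
are large enough, no effective description exists. This happens when a program returns
two functions. It also happens, without any tensor of function types, when a program
passes one function to its environment. Consequently, a model in which the definable
elements are dense must assign an uncomputable set of observable behaviours to some
fixed finite type.

The obstruction comes from a single Bell scenario whose quantum correlations cannot be
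approximated. We obtained it by compiling the games of \cite{JNVWY} into the
coefficients of one fixed system of operator equations.

Several questions remain. Our constant $m_0$ is explicit but large, and the dichotomy
concerns the shape of a type. We do not know whether $\Def(A)$ is computable for small
types such as $(\qubit\lol\qubit)\otimes(\qubit\lol\qubit)$. Theorem~\ref{bell} concerns
a family of Bell functionals in a fixed scenario, and does not show that the quantum
value of any one of them is an uncomputable number. Finally, although our programs may
use duplicable functions, we have not classified the types in which $!$ itself occurs.

\begin{thebibliography}{99}

\bibitem{CDP09} G.~Chiribella, G.~M. D'Ariano and P.~Perinotti. Theoretical framework
for quantum networks. {\em Phys. Rev. A} 80, 022339, 2009.

\bibitem{CdV20} P.~Clairambault and M.~de Visme. Full abstraction for the quantum
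lambda-calculus. {\em Proc. ACM Program. Lang.} 4 (POPL), 2020.

\bibitem{CPW15} T.~Cubitt, D.~P\'erez-Garc\'ia and M.~Wolf. Undecidability of the
spectral gap. {\em Nature} 528, 207--211, 2015.

\bibitem{DLTW08} A.~Doherty, Y.-C. Liang, B.~Toner and S.~Wehner. The quantum moment
problem and bounds on entangled multi-prover games. In {\em Proc. CCC}, 2008.

\bibitem{FMS} H.~Fu, C.~A. Miller and W.~Slofstra. The membership problem for
constant-sized quantum correlations is undecidable. arXiv:2101.11087.

\bibitem{GH24} I.~Goldbring and B.~Hart. The universal theory of the hyperfinite
II$_1$ factor is not computable. {\em Bull. Symb. Log.} 30, 2024.

\bibitem{GW07} G.~Gutoski and J.~Watrous. Toward a general theory of quantum games. In
{\em Proc. STOC}, 2007.

\bibitem{HM04} J.~W. Helton and S.~McCullough. A Positivstellensatz for non-commutative
polynomials. {\em Trans. Amer. Math. Soc.} 356, 3721--3737, 2004.

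\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright and H.~Yuen.
${\rm MIP}^*={\rm RE}$. arXiv:2001.04383.

\bibitem{KU19} A.~Kissinger and S.~Uijlen. A categorical semantics for causal structure.
{\em Log. Methods Comput. Sci.} 15(3), 2019.

\bibitem{KPY23} L.~K\"uhne, R.~Pendavingh and G.~Yashfe. Von Staudt constructions for
skew-linear and multilinear matroids. {\em Combinatorial Theory} 3, 2023.

\bibitem{Loa01} R.~Loader. The undecidability of $\lambda$-definability. In {\em Logic,
Meaning and Computation}, Kluwer, 2001.

\bibitem{Mal10} O.~Malherbe. {\em Categorical models of computation: partially traced
categories and presheaf models of quantum computation}. PhD thesis, University of
Ottawa, 2010. arXiv:1301.5087.

\bibitem{NPA08} M.~Navascu\'es, S.~Pironio and A.~Ac\'in. A convergent hierarchy of
semidefinite programs characterizing the set of quantum correlations. {\em New J. Phys.}
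10, 073013, 2008.

\bibitem{PSV14} M.~Pagani, P.~Selinger and B.~Valiron. Applying quantitative semantics to
higher-order quantum computing. In {\em Proc. POPL}, 2014. arXiv:1311.2290.

\bibitem{PSSTW16} V.~Paulsen, S.~Severini, D.~Stahlke, I.~Todorov and A.~Winter.
Estimating quantum chromatic numbers. {\em J. Funct. Anal.} 270, 2188--2222, 2016.

\bibitem{Sel04} P.~Selinger. Towards a semantics for higher-order quantum computation. In
{\em Proc. QPL 2004}, TUCS General Publication 33, 127--143.

\bibitem{SV08} P.~Selinger and B.~Valiron. On a fully abstract model for a quantum linear
functional language. {\em Electron. Notes Theor. Comput. Sci.} 210, 123--137, 2008.

\bibitem{SV09} P.~Selinger and B.~Valiron. Quantum lambda calculus. In {\em Semantic
Techniques in Quantum Computation}, Cambridge University Press, 135--172, 2009.

\bibitem{Sion58} M.~Sion. On general minimax theorems. {\em Pacific J. Math.} 8,
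171--176, 1958.

\bibitem{Slo19} W.~Slofstra. The set of quantum correlations is not closed. {\em Forum
Math. Pi} 7, 2019. arXiv:1703.08618.

\bibitem{TA24} T.~Tsukada and K.~Asada. Enriched presheaf model of quantum FPC. {\em Proc.
ACM Program. Lang.} 8 (POPL), 2024.

\bibitem{Val08} B.~Valiron. {\em Semantics for a higher-order functional programming
language for quantum computation}. PhD thesis, University of Ottawa, 2008.

\bibitem{WDAB21} J.~Wechs, H.~Dourdent, A.~A. Abbott and C.~Branciard. Quantum circuits
with classical versus quantum control of causal order. {\em PRX Quantum} 2, 030335, 2021.

\end{thebibliography}

\end{document}
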